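\documentclass[a4paper,10pt,oneside,article]{memoir}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\ms}{SS}
\DeclareMathOperator{\pr}{pr}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\mhom}{\mu hom}
\newcommand{\msh}{\mu\mathrm{sh}}
\newcommand{\ori}{\mathrm{or}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\As}{\mathcal{A}}
\newcommand{\Cs}{\mathcal{C}}
\newcommand{\Fs}{\mathcal{F}}
\newcommand{\Gs}{\mathcal{G}}
\newcommand{\Ws}{\mathcal{W}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{Thm}{Theorem}[chapter]
\newtheorem{Proposition}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Corollary}[Thm]{Corollary}
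\theoremstyle{definition}
\newtheorem{Definition}[Thm]{Definition}
\newtheorem{Remark}[Thm]{Remark}

\begin{document}
\pagestyle{plain}

\begin{center}
{\Huge Legendrians without Reeb Chords and\\[4pt] the Topology of Nearby Lagrangians}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\noindent\textbf{Abstract:} A closed exact Lagrangian in $T^*N$ lifts to a Legendrian in $J^1N$ with no Reeb chords for the standard contact form. By work of Kragh and Abouzaid it projects to $N$ by a homotopy equivalence. We prove that this remains true when the standard form is replaced by any contact form with complete Reeb flow, and that it suffices to exclude chords up to an explicit and optimal length. In dimension at least six we also determine which manifolds occur: up to homeomorphism they are exactly those $h$-cobordant to $N$. In particular the homotopy equivalence need not be simple.

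\tableofcontents*

\chapter{Introduction}

Let $N$ be a closed connected smooth manifold of dimension $n\geq 1$, and give $J^1N=T^*N\times\R$ the contact form $\alpha=dz-\lambda$. Let $\Lambda\subset J^1N$ be a non-empty closed Legendrian submanifold, and let $p\colon\Lambda\to N$ be the projection. The Reeb flow of $\alpha$ is the translation $\rho_c$ by $c$ in the coordinate $z$. The map $\Lambda\to T^*N$ is an exact Lagrangian immersion, and it is an embedding precisely when $\Lambda$ has no Reeb chords for $\alpha$. In that case Kragh \cite{Kra} proved that $p$ is a homology equivalence after passing to a finite cover, and Abouzaid's appendix to that paper upgrades this to a homotopy equivalence.

This hypothesis singles out one contact form, and we will show that any other will do. A contact form $f\alpha$, with $f\colon J^1N\to\R$ smooth and positive, is called \textbf{complete} if its Reeb flow exists for all time. We impose no other condition at infinity. Define
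\begin{align*}
 \ell=\max\{c\geq0\mid\rho_c\Lambda\cap\Lambda\neq\emptyset\}
 \qquad\text{and}\qquad
 K_T=\bigcup_{0\leq c\leq T}\rho_c\Lambda .
\end{align*}
So $\ell$ is the length of the longest chord for $\alpha$, and $\ell=0$ for an embedded Lagrangian. We say that $p$ is \textbf{induced by an $h$-cobordism} $W$ from $\Lambda$ to $N$ if it is homotopic to the inclusion $\Lambda\subset W$ followed by a retraction onto $N$.

\begin{MainTheorem}
 Assume that for some complete contact form $f\alpha$ the Legendrian $\Lambda$ has no Reeb chord of length at most $\ell\cdot\max_{K_\ell}f$. Then $p$ is a homotopy equivalence. If $n\geq5$ it is induced by a topological $h$-cobordism.
\end{MainTheorem}

Nothing is assumed about connectedness, orientations or the Maslov class. For $\ell=0$ and $f=1$ the first statement is the theorem of Kragh and Abouzaid. Read in the other direction, the theorem produces a Reeb chord, for every complete contact form, on every $\Lambda$ for which $p$ is not a homotopy equivalence. The bound on the length is optimal. Indeed, the sphere with front $z=\pm(1-|q|^2)^{3/2}$ over a coordinate patch has $p$ null-homotopic, and its only chord for $\alpha$ has length $\ell$.

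The conclusion is optimal as well, in the sense that every $h$-cobordism occurs.

\begin{Thm}\label{thm:jet}
 If $n\geq6$ and $N'$ is smoothly $h$-cobordant to $N$, then $J^1N'$ is contactomorphic to $J^1N$.
\end{Thm}

\begin{Corollary}\label{cor:class}
 For $n\geq6$ the following conditions on a closed topological $n$-manifold $M$ are equivalent.
 \begin{enumerate}
 \item $M$ is topologically $h$-cobordant to $N$.
 \item $M$ has a smooth structure for which $J^1M$ is contactomorphic to $J^1N$.
 \item $M$ is homeomorphic to a Legendrian in $J^1N$ which has no Reeb chords for some complete contact form.
 \end{enumerate}
\end{Corollary}

\begin{proof}
 Topological $h$-cobordisms on $N$ are classified by their torsion \cite{KiS}, and every torsion is realized by a smooth one \cite{Mil66}. So Theorem~\ref{thm:jet} shows that 1 implies 2. Transporting the zero section and the standard form of $J^1M$ shows that 2 implies 3. The Main Theorem shows that 3 implies 1.
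\end{proof}

For example, $L(7,1)\times S^4$ and $L(7,2)\times S^4$ are $h$-cobordant but not simple homotopy equivalent \cite{Mil61}. Abouzaid and Kragh \cite{AK} proved that $p$ is a simple homotopy equivalence when $\ell=0$. So their refinement is false in our generality, and the Main Theorem applies to Legendrians which are not even homeomorphic to an embedded exact Lagrangian in $T^*N$.

Since there is no condition at infinity, we can also apply the theorem to forms lifted from a closed manifold. This gives a case of Arnold's chord conjecture.

\begin{Corollary}
 Let $M$ be a closed manifold whose universal cover is diffeomorphic to $\R^{n+1}$. Then every closed connected Legendrian in $S^*M$ whose fundamental group maps trivially to $\pi_1(M)$ has a Reeb chord for every contact form.
\end{Corollary}

\begin{proof}
 A contact form on $S^*M$ lifts to a complete one on $S^*\R^{n+1}\cong J^1S^n$. The union of two distinct lifts of the Legendrian is closed and disconnected, so it has a chord by the Main Theorem. This chord projects to a chord in $S^*M$.
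\end{proof}

For embedded Lagrangians with vanishing Maslov class, the homology equivalence goes back to Fukaya, Seidel and Smith \cite{FSS} in the simply connected case, and the homotopy equivalence to Abouzaid \cite{Abo}. Guillermou \cite{Gui} later reproved the general case using sheaves. Abouzaid, \'Alvarez-Gavela, Courte and Kragh \cite{AACK} showed that the normal invariant is $2$-torsion. A recent preprint \cite{OAI} gives a counterexample to the Nearby Lagrangian conjecture itself, with the Lagrangian diffeomorphic to the base. All of these concern the case $\ell=0$.

Chords for arbitrary contact forms were found by Mohnke \cite{Moh} in boundaries of subcritical Stein domains, and more recently in various cosphere bundles \cite{BC,GZ}. In jet spaces, Entov and Polterovich \cite{EP} found chords between two Legendrians, and Li \cite{Li} counted chords of Legendrians which are assumed to support a sheaf. Hu, Shende and Wang \cite[Appendix~B]{HSW} relate the absence of chords to a localization sequence of categories.

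The proof of the Main Theorem follows the outline of Guillermou's. We lift microsheaves on $\Lambda$ to sheaves on $N\times\R$, and we compare these sheaves both with local systems on $\Lambda$ and with local systems on $N$. Guillermou achieves both steps by translating a copy of $\Lambda$ to infinity, which is possible only when $\ell=0$. In our situation the translated copy crosses $\Lambda$. The copy moved by the other Reeb flow does not, but we have no control over where it goes. The main idea is to place the two motions in a single two-parameter family which is monotone in both variables.

Section~\ref{cha:sheaves} lists the results on sheaves that we use, and Section~\ref{cha:family} constructs the family. In Section~\ref{cha:quant} we lift microsheaves by integrating over an interval in the family, and in Section~\ref{cha:restr} we prove the two comparisons. Section~\ref{cha:type} deduces that $p$ is a homotopy equivalence. In Section~\ref{cha:alg} we show that the endomorphism sheaf of a lift is an algebraic $h$-cobordism from $\Lambda$ to $N$. Section~\ref{cha:proof} collects the pieces. Theorem~\ref{thm:jet} is independent of the rest and is proved in Appendix~\ref{cha:jet}.

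\begin{Remark}
 We do not prove that the $h$-cobordism in the Main Theorem can be chosen smooth. So the smooth version of Corollary~\ref{cor:class} is not settled here.
\end{Remark}

\chapter{Sheaves and Microsheaves}\label{cha:sheaves}

In this section we fix notation and state the known results that we need. Let $k$ be $\Z$ or a prime field. Sheaves take values in the unbounded derived $\infty$-category $D(k)$, and all functors are derived. See \cite[Section~2]{KL} for the theory of \cite{KS} in this setting. We write $\Loc(Y)$ for the category of locally constant sheaves on $Y$. For connected $Y$ this is the category of modules over $C_*(\Omega Y;k)$.

Put $X=N\times\R$, with projection $\pi\colon X\to N$, and let $\tau$ be the covector coordinate dual to $z$. We write $\ms(F)$ for the microsupport of $F$, and $\ms^\infty(F)\subset S^*X$ for the image of its non-zero part. We identify $J^1N$ with $\{\tau>0\}\subset S^*X$ in such a way that $\ms^\infty(k_{\{z\geq u(q)\}})$ is the $1$-jet of $u$. We assume that $N$ and $\Lambda$ are real analytic, which is justified in Remark~\ref{rem:generic}.

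The \textbf{speed} of an isotopy is $\alpha$ evaluated on its velocity. An isotopy is called positive, or non-negative, if its speed is. The covector coordinate dual to a parameter is denoted by $\sigma$.

\begin{itemize}
\item[S1)] Let $\Gs$ be a sheaf on $X\times I$, with $I$ an open interval, such that all non-zero covectors in $\ms(\Gs)$ have non-zero $X$-component. Let $J$ be an interval with compact closure in $I$. If $\xi$ lies in the microsupport of $\pr_{X*}(\Gs\otimes k_{X\times J})$, then $(\xi,0)\in\ms(\Gs)+\ms(k_{X\times J})$ at some point of $\overline J$ \cite[Propositions 5.4.4 and 5.4.14]{KS}. Here $\ms(k_J)$ is $\{\sigma\geq0\}$ at a closed left or an open right end point, and $\{\sigma\leq0\}$ at a closed right end point.

\item[S2)] Let $\phi_a$ be a family of compactly supported contactomorphisms of $J^1N$, parametrized by an interval or a rectangle, with $\phi_0$ the identity. Any sheaf $F$ on $X$ extends to a sheaf on the product of $X$ and the parameter space, whose slices $\phi_aF$ satisfy $\ms^\infty(\phi_aF)=\phi_a\ms^\infty(F)$. On the microsupport of the extension $\sigma$ equals $-\tau$ times the speed, and the extension depends only on the motion of $\ms^\infty(F)$. Each functor $F\mapsto\phi_aF$ is an equivalence, and it changes nothing for $|z|$ large \cite[Theorem 3.7 and Proposition 3.12]{GKS}. In particular sheaves can be \textbf{transported} along isotopies of closed Legendrians.

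\item[S3)] If the family is non-negative in each variable, there are \textbf{continuation maps} $\phi_aF\to\phi_bF$ for $a\leq b$. They are compatible with composition and are the identity for $|z|$ large \cite[Section~3]{Kuo}. Assume that $F$ and $F'$ have compact support, and that $\ms^\infty(\phi_{a'}F)$ misses $\ms^\infty(F')$ for all $a'\neq a$ on the segment from $a$ to $b$. Then $\Hom(F',\phi_aF)\to\Hom(F',\phi_bF)$ is an isomorphism \cite[Proposition 3.18]{Kuo}, \cite{Zho}.

\item[S4)] Microsheaves supported on $\Lambda$ form a locally constant sheaf of categories on $\Lambda$ with stalk $D(k)$. Let $\msh(\Lambda)$ be its category of global sections. A sheaf $F$ with $\ms^\infty(F)$ contained in a disjoint union $\Lambda\sqcup\Lambda'$ of closed Legendrians defines an object $m(F)$ of $\msh(\Lambda)$. The functor $m$ preserves limits and colimits, and $m(F)=0$ exactly when $\ms^\infty(F)$ misses $\Lambda$. The sheaf of morphisms from $m(F)$ to $m(F')$ is $\mhom(F,F')|_\Lambda$. Transport along an isotopy of $\Lambda\sqcup\Lambda'$ which fixes $\Lambda$ does not change $m(F)$ \cite[Part~10]{Gui}, \cite{NS,KL}.

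\item[S5)] For small $\epsilon>0$, every object of $\msh(\Lambda)$ is isomorphic to $m(G)$ for a compactly supported sheaf $G$ with $\ms^\infty(G)\subset\Lambda\sqcup\rho_\epsilon\Lambda$ \cite[Part~11]{Gui}, \cite{NS}, \cite[Section~4]{KL}.

\item[S6)] Let $F$ and $F'$ have compact support, and let their microsupports lie in a closed analytic Legendrian $\Lambda'\subset J^1N$. For small $\epsilon>0$ there is a fiber sequence \cite[Section~4]{KL}
\begin{align*}
 \Hom(\rho_\epsilon F,F')\to\Hom(F,F')\to\Gamma(\Lambda';\mhom(F,F')).
\end{align*}

\item[S7)] A microsheaf is \textbf{simple} if it locally corresponds to a shift of $k$. If $\msh(\Lambda)$ contains a simple object, the Maslov class of $\Lambda$ vanishes. Conversely it contains one if the Maslov class and the relative second Stiefel-Whitney class both vanish \cite[Part~10]{Gui}.
\end{itemize}

\begin{Definition}
 Let $\Fs$ be the category of sheaves $F$ on $X$ which vanish for $z\ll0$ and satisfy $\ms^\infty(F)\subset\Lambda$. For $z\gg0$ such a sheaf is the pull back of a local system on $N$, which we denote by $e(F)$.
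\end{Definition}

So we have two restriction functors
\begin{align*}
 \msh(\Lambda)\xleftarrow{\ m\ }\Fs\xrightarrow{\ e\ }\Loc(N).
\end{align*}
The category $\Fs$ is closed under limits and colimits of sheaves, and $e$ preserves these. For $V\in\Loc(N)$ we write $V\otimes F$ for $\pi^*V\otimes F$. This lies in $\Fs$, and $e(V\otimes F)=V\otimes e(F)$. We also use the notation $e$ for transports of objects of $\Fs$.

\begin{Remark}\label{rem:trunc}
 S3 and S6 apply to objects of $\Fs$ and their transports, although these do not have compact support. Indeed, for large $h$ the sheaf $F^h=F\otimes k_{\{z<h\}}$ has compact support, and its microsupport gains only the copy $N_h$ of the zero section at height $h$. For $h'>h\gg0$ we have $\Hom(F^h,F'^{\,h'})=\Hom(F,F')$, and $N_h$ is disjoint from $N_{h'}$.
\end{Remark}

The next lemma is the part of Guillermou's argument \cite[Part~12]{Gui} that survives in the presence of chords.

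\begin{Lemma}\label{lem:far}
 Let $F,F'\in\Fs$ and $c>\ell$. Then $e\colon\Hom(F,\rho_cF')\to\Hom(eF,eF')$ is an isomorphism, and $\Hom(\rho_cF,F')=0$.
\end{Lemma}

\begin{proof}
 By S3, applied to $\rho_cF'$ and $\rho_{-c}F'$, neither statement depends on $c>\ell$. So we may take $c$ large. Since $\tau\geq0$ on the microsupports, the cut-off lemma \cite[Proposition 5.2.3]{KS} shows that the restriction $\pi_*F\to eF$ is an isomorphism. Hence $\pi_!F=0$. The same holds for $F'$ and for translates.

 For large $c$ the sheaf $F$ equals $\pi^*eF$ near the support of $\rho_cF'$. So
 \begin{align*}
  \Hom(F,\rho_cF')=\Hom(eF,\pi_*\rho_cF')=\Hom(eF,eF').
 \end{align*}
 Likewise $\Hom(\rho_cF,F')=\Hom(\rho_cF,\pi^*eF')=\Hom(\pi_!\rho_cF,eF'[-1])=0$.
\end{proof}

\chapter{The Two-Parameter Family}\label{cha:family}

In this section we isolate what we use about the contact form $f\alpha$, and we compare its Reeb flow with the translations.

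\begin{Definition}\label{def:push}
 A \textbf{long push-off} of $\Lambda$ is a positive Legendrian isotopy $\Lambda_t$, $t\in[0,T]$, with $\Lambda_0=\Lambda$ and $T>\ell$, such that
 \begin{itemize}
 \item $\Lambda_t\cap\Lambda=\emptyset$ for all $t>0$, and
 \item the speed is greater than $1$ at all points of $\Lambda_t\cap K_T$.
 \end{itemize}
\end{Definition}

\begin{Lemma}\label{lem:push}
 Under the assumption of the Main Theorem, $\Lambda$ has a long push-off.
\end{Lemma}

\begin{proof}
 The lengths of the chords for $f\alpha$ form a closed set which is bounded away from $0$. So there are $\kappa>\max_{K_\ell}f$ and $T>\ell$ such that no chord has length at most $\kappa T$. Decreasing $T$ towards $\ell$ we may assume that $f<\kappa$ on $K_T$. Let $\Lambda_t$ be the image of $\Lambda$ under the Reeb flow of $f\alpha$ at time $\kappa t$. Its speed is $\kappa/f$.
\end{proof}

From now on we assume only that $\Lambda$ has a long push-off. So the Main Theorem also holds for time dependent positive flows.

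\begin{Remark}\label{rem:generic}
 The conditions in Definition~\ref{def:push} survive when we apply a small contact isotopy to all the $\Lambda_t$, and the homotopy class of $p$ does not change. We may therefore assume that the front projection $\Lambda\to X$ has finite multiplicity at each point, which is an open and dense condition. We may further assume that $\Lambda$ is real analytic \cite[Chapter~6]{CE}.
\end{Remark}

\begin{Lemma}\label{lem:family}
 There are compactly supported contactomorphisms $\phi_{c,s}$ of $J^1N$, for $(c,s)\in[0,T]^2$, which are non-negative in both variables and start at the identity, such that $\Lambda(c,s)=\phi_{c,s}\Lambda$ has the following properties for all small $\epsilon>0$.
 \begin{itemize}
 \item[a)] $\Lambda(c,0)=\rho_c\Lambda$ and $\Lambda(t,t)=\Lambda_t$.
 \item[b)] $\Lambda(c,s)$ misses $\Lambda$ along the broken line $\gamma$ from $(\epsilon,0)$ through $(\epsilon,\epsilon)$ to $(T,T)$.
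 \item[c)] $\rho_c\Lambda(T,\epsilon)$ misses $\Lambda$ for all $c\geq0$.
 \item[d)] The isotopy $t\mapsto\Lambda(T,t)$ is positive, and $\Lambda(T,t)$ misses $\rho_{T-t}\Lambda$ for $t>0$.
 \end{itemize}
\end{Lemma}

\begin{proof}
 The points through which some $\Lambda_t$ passes with speed at most $1$ form a compact set disjoint from $K_T$. Choose a compactly supported function $g\colon J^1N\to[0,1]$ which vanishes on this set and equals $1$ near $K_T$. Let $\theta_c$ be the contact flow with Hamiltonian $g$. Then $\theta_c\Lambda=\rho_c\Lambda$ for $c\in[0,T]$.

 The speed of $\Lambda_t$ is everywhere greater than $g$, so $s\mapsto\theta_{-s}\Lambda_s$ is a positive Legendrian isotopy. Extend it to a compactly supported non-negative contact isotopy $\psi_s$, and put $\phi_{c,s}=\theta_c\psi_s$. This gives a).

 For small $(c,s)\neq(0,0)$ the Legendrian $\Lambda(c,s)$ is the $1$-jet of a positive function in a standard neighborhood of $\Lambda$. Together with a) this gives b). Property c) holds for $\epsilon=0$ because $T>\ell$, and it is an open condition. Finally $\Lambda(T,t)=\theta_T\psi_t\Lambda=\theta_{T-t}\Lambda_t$ while $\rho_{T-t}\Lambda=\theta_{T-t}\Lambda$, which gives d).
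\end{proof}

\chapter{The Quantization of Microsheaves}\label{cha:quant}

In this section we remove the second copy of $\Lambda$ from the sheaves in S5. We know how to move this copy to $\Lambda(T,T)$, and we know how to get rid of it once it is at $\Lambda(T,\epsilon)$. The direct path between these positions may cross $\Lambda$. Instead we move \emph{both} components, in opposite directions, and integrate over time. Each component then contributes at only one end point.

\begin{Proposition}\label{prop:surj}
 The functor $m\colon\Fs\to\msh(\Lambda)$ is essentially surjective.
\end{Proposition}

\begin{proof}
 Let $A\in\msh(\Lambda)$, and take the sheaf given by S5. By b) we may transport it along the isotopy $\Lambda\sqcup\Lambda(c,s)$, $(c,s)\in\gamma$. We get a compactly supported sheaf $G$ with
 \begin{align*}
  \ms^\infty(G)\subset\Lambda\sqcup\Lambda_T\qquad\text{and}\qquad m(G)\cong A.
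 \end{align*}
 By d) we have another isotopy of embedded Legendrians
 \begin{align*}
  t\mapsto\rho_{T-t}\Lambda\sqcup\Lambda(T,t),\qquad t\in[\epsilon,T],
 \end{align*}
 and it ends at $\Lambda\sqcup\Lambda_T$. Extend it to an open interval $I\supset[\epsilon,T]$, and let $\Gs$ be the sheaf on $X\times I$ from S2 whose slice at $T$ is $G$. The first component has speed $-1$ and the second has positive speed. So on $\ms(\Gs)$ we have $\sigma>0$ over the first component and $\sigma<0$ over the second. Define
 \begin{align*}
  G'=\pr_{X*}(\Gs\otimes k_{X\times[\epsilon,T]})\qquad\text{and}\qquad G''=\pr_{X*}(\Gs\otimes k_{X\times[\epsilon,T[}).
 \end{align*}
 These have compact support, and there is a fiber sequence $G''\to G'\to G$.

 We now apply S1. Interior times contribute nothing, since $\sigma\neq0$ there. At $t=\epsilon$ we may add $\sigma\geq0$, so only the second component contributes. At $t=T$ only the first component contributes to $G'$, and only the second to $G''$. Thus
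 \begin{align*}
  \ms^\infty(G')\subset\Lambda\sqcup\Lambda(T,\epsilon)\qquad\text{and}\qquad\ms^\infty(G'')\subset\Lambda_T\cup\Lambda(T,\epsilon).
 \end{align*}
 The last set misses $\Lambda$, so $m(G')\cong m(G)\cong A$.

 Choose $h$ such that the front of $\Lambda$ lies in $\{z<h\}$. By c) we may transport $G'$ by fixing $\Lambda$ and translating $\Lambda(T,\epsilon)$ until its front lies in $\{z>h+1\}$. Restrict the result to $\{z<h+1\}$, and pull it back by a diffeomorphism from $\R$ to ${]-\infty,h+1[}$ which is the identity below $h$. This is an object $F\in\Fs$ with $m(F)\cong A$.
\end{proof}

\chapter{The Two Restriction Functors}\label{cha:restr}

In this section we prove that $e$ and $m$ are fully faithful. Continuation along the diagonal of the square $[0,T]^2$ induces an isomorphism, and it factors through the corner $(T,0)$, where Lemma~\ref{lem:far} applies.

\begin{Proposition}\label{prop:ff}
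 The functor $e\colon\Fs\to\Loc(N)$ is fully faithful, and $m\colon\Fs\to\msh(\Lambda)$ is an equivalence.
\end{Proposition}

\begin{proof}
 Let $F,F'\in\Fs$. By a) and S2 we have $\phi_{c,0}F=\rho_cF$, and the same for $F'$. The continuation maps give a factorization of $e$ as
 \begin{align*}
  \Hom(F,F')\xrightarrow{u}\Hom(F,\phi_{T,0}F')\xrightarrow{v}\Hom(F,\phi_{T,T}F')\xrightarrow{w}\Hom(eF,eF').
 \end{align*}
 The composite $vu$ is an isomorphism by S3, since $\Lambda(t,t)$ misses $\Lambda$ for $t>0$. The composite $wv$ is an isomorphism by Lemma~\ref{lem:far}. So $v$ has both a left and a right inverse, and all three maps are isomorphisms. This proves the first statement.

 For the second we use the inverse family, which is non-positive in both variables. Put
 \begin{align*}
  H(c,s)=\Hom(F,\phi_{c,s}^{-1}F')\cong\Hom(\phi_{c,s}F,F').
 \end{align*}
 We have continuation maps
 \begin{align*}
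  H(T,T)\to H(T,0)\to H(\epsilon,0).
 \end{align*}
 Their composite is also the continuation map along $\gamma$. By b) the Legendrian $\phi_{c,s}^{-1}\Lambda$ misses $\Lambda$ along $\gamma$, so the composite is an isomorphism by S3. But $H(T,0)=\Hom(\rho_TF,F')$ vanishes by Lemma~\ref{lem:far}. Hence $\Hom(\rho_\epsilon F,F')=H(\epsilon,0)=0$. So $m$ is fully faithful by S6, and it is an equivalence by Proposition~\ref{prop:surj}.
\end{proof}

Assume that $F_0\in\Fs$ has $m(F_0)$ simple. By S4 the functor $\mhom(m(F_0),-)$ is then an equivalence from $\msh(\Lambda)$ to $\Loc(\Lambda)$, since it is so locally. We get an equivalence
\begin{align}\label{eq:mu}
 \mu=\mhom(F_0,-)|_\Lambda\colon\Fs\to\Loc(\Lambda),\qquad\mu(F_0)=k_\Lambda,\qquad\mu(V\otimes F)\cong p^*V\otimes\mu(F).
\end{align}
For the last formula, note that there is a natural map from right to left. It is an isomorphism because $V$ is locally constant and both sides commute with colimits in $V$.

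\chapter{The Homotopy Type of $\Lambda$}\label{cha:type}

In this section we deduce that $p$ is a homotopy equivalence. The first step uses the fact that $\Loc(N)$ has no proper non-zero tensor ideals over a field. A similar principle underlies the work of Lazarev and Sylvan \cite{LS} on subdomains of cotangent bundles.

\begin{Lemma}\label{lem:ideal}
 Let $k$ be a field, and assume that $\msh(\Lambda)\neq0$. Then $e$ is an equivalence. If $F_1\in\Fs$ is the object with $e(F_1)=k_N$, then every stalk of $m(F_1)$ has finite total dimension.
\end{Lemma}

\begin{proof}
 By Proposition~\ref{prop:ff} the essential image of $e$ contains some $E\neq0$. It is closed under shifts, colimits and tensoring with any local system. Let $x\in N$, and let $x_!\colon D(k)\to\Loc(N)$ be the left adjoint of the stalk functor. Then $x_!k\otimes E\cong x_!(E_x)$ is a non-empty sum of shifts of $x_!k$. So the image contains $x_!k$, which generates $\Loc(N)$. Thus $e$ is an equivalence.

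 For any family $W_i\in D(k)$ the map $(\prod W_i)\otimes F_1\to\prod(W_i\otimes F_1)$ is an isomorphism, since it becomes one after applying $e$. Let $M$ be a stalk of $m(F_1)$. Since $m$ preserves limits and colimits, the map
 \begin{align*}
  \Bigl(\prod W_i\Bigr)\otimes M\to\prod(W_i\otimes M)
 \end{align*}
 is an isomorphism. Index the family by a homogeneous basis $b_i$ of $H^*(M)$, and let $W_i$ be the shift of $k$ which puts $1\otimes b_i$ in degree $0$. The element $(1\otimes b_i)_i$ is in the image only if the basis is finite.
\end{proof}

\begin{Lemma}\label{lem:maslov}
 If $\Lambda$ is connected and $k=\F_2$, then $\msh(\Lambda)$ contains a simple object.
\end{Lemma}

\begin{proof}
 Locally a simple object is unique up to shift, and over $\F_2$ its space of automorphisms is contractible. So the germs of simple objects form a principal $\Z$-cover $\widehat\Lambda\to\Lambda$, and we need a section.

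 The direct sum of all the germs over each point is a non-zero object of $\msh(\Lambda)$, so Lemma~\ref{lem:ideal} applies. For $A\in\widehat\Lambda$ consider the stalk of $\mhom(A,m(F_1))$. It is locally constant in $A$ and finite dimensional. It is non-zero because $m(F_1)\neq0$ and $\Lambda$ is connected. Shifting $A$ shifts its degrees. So the germs $A$ for which the lowest non-zero degree is $0$ form a section.
\end{proof}

\begin{Lemma}\label{lem:pull}
 If $k$ is a field and $\msh(\Lambda)$ contains a simple object, then $p^*\colon\Loc(N)\to\Loc(\Lambda)$ is an equivalence.
\end{Lemma}

\begin{proof}
 Lift the simple object to $F_0\in\Fs$ and put $E=e(F_0)$. Since $e$ is an equivalence we have $F_0\cong E\otimes F_1$. By Equation~\eqref{eq:mu} this gives $k_\Lambda\cong p^*E\otimes\mu(F_1)$, so $E$ has rank one. Hence $V\mapsto V\otimes F_0$ is an equivalence from $\Loc(N)$ to $\Fs$. Its composite with the equivalence $\mu$ is $p^*$.
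\end{proof}

\begin{Proposition}\label{prop:he}
 The map $p$ is a homotopy equivalence, and $\msh(\Lambda)$ contains a simple object for every $k$.
\end{Proposition}

\begin{proof}
 Assume first that $\Lambda$ is connected. By Lemma~\ref{lem:maslov} and S7 the Maslov class vanishes. By Lemma~\ref{lem:pull} the map $p$ is an isomorphism on cohomology with $\F_2$ coefficients. As in \cite{FSS,Kra}, Wu's formula then shows that $p$ preserves the Stiefel-Whitney classes. So by S7 there is a simple object for every $k$, and $p^*$ is an equivalence over every prime field.

 The left adjoint of $p^*$ is then also an equivalence. It sends $y_!k$ to $p(y)_!k$ for $y\in\Lambda$, and on endomorphisms it induces $C_*(\Omega\Lambda;k)\to C_*(\Omega N;k)$. So $\Omega p$ is a homology isomorphism over every prime field, and hence over $\Z$. The components of loop spaces are simple spaces, so $\Omega p$ is a homotopy equivalence. Therefore so is $p$.

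 It remains to see that $\Lambda$ is connected. A long push-off of $\Lambda$ restricts to one of each component. So if there were two components, each would support a sheaf in $\Fs$ with $e$ equal to $k_N$. The morphisms between these two sheaves would be non-zero since $e$ is fully faithful, and zero since $m$ is.
\end{proof}

\chapter{The Algebraic $h$-Cobordism}\label{cha:alg}

In this section we take $k=\Z$, and we show that the structure invariant of $p$ vanishes. The self-duality that we use is the sheaf version of Sabloff duality \cite{Sab,KL}. We keep it as a statement about sheaves on $N$, and we keep track of its symmetry.

Let $Y$ be $X$ or $N$. A \textbf{constructible} sheaf on $Y$ will mean a subanalytically constructible one with perfect stalks. We put $\Cs^\vee=\sHom(\Cs,\Z_Y)$. A \textbf{form} on a constructible sheaf $\Cs$ with values in $\Z_Y[d]$ is a homotopy fixed point of $\Hom(\Cs\otimes\Cs,\Z_Y[d])$ under the flip. It is \textbf{Poincar\'e} if its adjoint $\Cs\to\Cs^\vee[d]$ is an isomorphism. A \textbf{null-cobordism} is then a map $\Ws\to\Cs$ of constructible sheaves, with a null-homotopy of the pulled back form, such that $\Ws\to\Cs\to\Ws^\vee[d]$ is a fiber sequence. We need two formal facts \cite[Section~1]{Ran}, \cite[Section~2]{CDH}.
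\begin{itemize}
\item[A1)] Given any form on $\As$ with values in $\Z_Y$, the cone of its adjoint $\As\to\As^\vee$ carries a Poincar\'e form with values in $\Z_Y[1]$. The map from $\As^\vee$ to the cone is a null-cobordism.
\item[A2)] A form preserving map between Poincar\'e objects, or between null-cobordisms, is the inclusion of an orthogonal summand. So its cone is again a Poincar\'e object, or a null-cobordism.
\end{itemize}

Since $p$ is a homotopy equivalence, cup product followed by integration along $p$ is a Poincar\'e form on $p_*\Z_\Lambda$ with values in $\Z_N$. We call it the intersection form, and we normalize its sign so that the unit $\Z_N\to p_*\Z_\Lambda$ preserves forms. Let $\Cs_p$ be the cone of the unit. We call a constructible sheaf $\Cs$ on $N$ \textbf{acyclic} if $\Gamma(N;\Cs\otimes V)=0$ for all $V\in\Loc(N)$. So $\Cs_p$ is an acyclic Poincar\'e object.

\begin{Lemma}\label{lem:ranicki}
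 Let $n\geq5$. If $\Cs_p$ has a null-cobordism $\Ws\to\Cs_p$ with $\Ws$ acyclic, then $p$ is induced by a topological $h$-cobordism.
\end{Lemma}

\begin{proof}
 We translate Ranicki's classification of manifold structures into sheaves. Triangulate $N$ so that $p_*\Z_\Lambda$ and $\Ws$ are constructible with respect to the simplices. Such a sheaf $\Cs$ amounts to the finite diagram of perfect complexes $\Cs_\Delta=\Gamma(D(\Delta);\Cs)$, where $D(\Delta)$ is the cell dual to the simplex $\Delta$. We have $\Gamma(N;\Cs)=\lim_\Delta\Cs_\Delta$, and Verdier duality gives
 \begin{align}\label{eq:forms}
  \Hom(\Cs\otimes\Cs,\Z_N)\cong\colim_\Delta\Hom(\Cs_\Delta\otimes\Cs_\Delta,\ori_\Delta)[-n],
 \end{align}
 where $\ori$ is the orientation sheaf of $N$. So our Poincar\'e objects are, after dualizing each $\Cs_\Delta$, the $n$-dimensional locally Poincar\'e symmetric complexes over $N$ of \cite{Ran}. See also \cite[Section~6]{CDH}. Acyclic objects are globally contractible, and $\Cs_p$ is the symmetrization of the quadratic kernel of $p$ over the dual cells.

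 This kernel represents the structure invariant $s(p)\in\mathbb S_{n+1}(N)$. For $n\geq5$ it vanishes exactly when $p$ is induced by a topological $h$-cobordism \cite[Section~18 and Appendix~A]{Ran}. The group $\mathbb S_{n+1}(N)$ is the cobordism group of globally contractible, locally Poincar\'e quadratic complexes, subject to connectivity conditions. Forgetting these conditions is injective. Indeed, let $\mathbb L$ be the quadratic $L$-spectrum of $\Z$ and $\mathbb L\langle1\rangle$ its $1$-connective cover. The kernel is a quotient of $H_{n+1}(N;\mathbb L/\mathbb L\langle1\rangle)$, which is zero because $N$ has dimension $n$ \cite[Section~25]{Ran}.

 It remains to see that symmetric and quadratic structures agree on acyclic objects. This is a form of an observation of Weiss \cite{Wei}. Their difference is the Tate construction of \eqref{eq:forms}, and the Tate construction commutes with the finite colimit. The functor $\Theta(M)=\Hom(M\otimes M,\Z)^{tC_2}$ on perfect complexes is exact. So for oriented $N$ the difference is a shift of
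 \begin{align*}
  \colim_\Delta\Theta(\Cs_\Delta)=\Theta(\Gamma(N;\Cs))=0.
 \end{align*}
 In general it is the homotopy orbit spectrum of the corresponding colimit over the orientation cover, which vanishes for the same reason. So the given null-cobordism lifts to a null-cobordism of the quadratic kernel, and $s(p)=0$.
\end{proof}

\begin{Proposition}\label{prop:null}
 The object $\Cs_p$ has an acyclic null-cobordism.
\end{Proposition}

\begin{proof}
 By Propositions~\ref{prop:ff} and~\ref{prop:he} there is an $F\in\Fs$ with $m(F)$ simple. It is constructible, since it has analytic Legendrian microsupport, has perfect microstalks, and vanishes for $z\ll0$ \cite[Section~4]{GPS}. For every $V\in\Loc(N)$, Proposition~\ref{prop:ff} and Equation~\eqref{eq:mu} give
 \begin{align*}
  \Hom(V,\sHom(eF,eF))\cong\Hom(V\otimes F,F)\cong\Hom(p^*V,\Z_\Lambda)\cong\Hom(V,\Z_N).
 \end{align*}
 So the unit $\Z_N\to\sHom(eF,eF)$ is an isomorphism.

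 Let $G=F^h$ be the truncation from Remark~\ref{rem:trunc}. Then $\mhom(G,G)$ is the constant sheaf $\Z$ both on $\Lambda$ and on $N_h$. Writing $j\colon\Lambda\to X$ for the front projection, Sato's triangle \cite[Section~4.4]{KS} reads
 \begin{align}\label{eq:sato}
  G^\vee\otimes G\to\sHom(G,G)\to j_*\Z_\Lambda\oplus\Z_{N\times\{h\}}.
 \end{align}
 The second map is unital. The first map is the adjoint of the trace form on $G^\vee\otimes G$, which pairs each factor $G^\vee$ with the factor $G$ from the other copy. This is a form in our sense, since the flip only exchanges the two evaluations. By A1 the last term in \eqref{eq:sato} carries a Poincar\'e form with values in $\Z_X[1]$, and $\sHom(G,G)$ is a null-cobordism of it.

 We identify this form. The two summands have disjoint supports, so they are orthogonal. By base change and Verdier duality,
 \begin{align*}
  \Hom(j_*\Z_\Lambda\otimes j_*\Z_\Lambda,\Z_X[1])\cong C_*(\Lambda\times_X\Lambda;\ori)[-n].
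 \end{align*}
 The map $j$ is finite by Remark~\ref{rem:generic}, and a piece of hypersurface in $X$ has at most one Legendrian lift to $J^1N$. So the complement of the diagonal in $\Lambda\times_X\Lambda$ has dimension less than $n$. The space of forms on $j_*\Z_\Lambda$ is therefore the discrete set $H_n(\Lambda;p^*\ori)\cong\Z$, generated by cup product and integration. A Poincar\'e form must be a generator. The same applies to the second summand.

 Now push forward by $\pi$, which is proper on the supports, and use the integration map $\pi_!\Z_X[1]\to\Z_N$. Put $\Ws'=\pi_*\sHom(G,G)$. After possibly changing the overall sign we get a null-cobordism as in the bottom row of
 \begin{align*}
  \xymatrix{
   \Z_N\ar[r]^-{(1,1)}\ar[d] & \Z_N\oplus\Z_N\ar[d]\\
   \Ws'\ar[r] & p_*\Z_\Lambda\oplus\Z_N,
  }
 \end{align*}
 where $p_*\Z_\Lambda$ has the intersection form and the vertical maps are the units. Pull the structure back to the top row. The form on $\Z_N\oplus\Z_N$ is $\langle1\rangle\oplus\langle\pm1\rangle$, and it vanishes on the diagonal. So the sign is negative, and the top row is itself a null-cobordism. By A2 the cone $\Ws$ of $\Z_N\to\Ws'$ is a null-cobordism of $\Cs_p$.

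 Finally let $V\in\Loc(N)$. Since $G$ is constructible with compact support, we have
 \begin{align*}
  \Gamma(N;\Ws'\otimes V)\cong\Hom(G,V\otimes G)\cong\Hom(F,V\otimes F)\cong\Gamma(\Lambda;p^*V),
 \end{align*}
 where the last step is Equation~\eqref{eq:mu}. Under this identification the unit induces $p^*\colon\Gamma(N;V)\to\Gamma(\Lambda;p^*V)$, which is an isomorphism. So $\Ws$ is acyclic.
\end{proof}

\chapter{Proof of the Main Theorem}\label{cha:proof}

We can now put the pieces together.

\begin{MainTheorem}
 Assume that for some complete contact form $f\alpha$ the Legendrian $\Lambda$ has no Reeb chord of length at most $\ell\cdot\max_{K_\ell}f$. Then $p$ is a homotopy equivalence. If $n\geq5$ it is induced by a topological $h$-cobordism.
\end{MainTheorem}

\begin{proof}[Proof of Main Theorem]
 By Lemma~\ref{lem:push} the Legendrian has a long push-off. Both conclusions depend only on the homotopy class of $p$, so we may perturb $\Lambda$ as in Remark~\ref{rem:generic}. The first statement is then Proposition~\ref{prop:he}. The second follows from Proposition~\ref{prop:null} and Lemma~\ref{lem:ranicki}.
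\end{proof}

\appendix
\chapter{Construction of Contactomorphisms}\label{cha:jet}

In this appendix we prove Theorem~\ref{thm:jet}. We push a cusp edge through an $h$-cobordism, and then use the infinite process of Mazur \cite{Maz}. Legendrians carrying Whitehead torsion appear in the work of Eliashberg and Gromov \cite{EG}, and Courte \cite{Cou} applied Mazur's method to symplectizations. All contact embeddings below have codimension zero. Two of them are \textbf{isotopic} if they are joined by a smooth path of contact embeddings.

\begin{Lemma}\label{lem:mazur}
 Let $a\colon Y'\to Y$ and $b\colon Y\to Y'$ be contact embeddings such that $ab$ and $ba$ are isotopic to the identity. Then $Y$ and $Y'$ are contactomorphic.
\end{Lemma}

\begin{proof}
 We construct embeddings $a_i$ isotopic to $a$ and $b_i$ isotopic to $b$, and exhaustions by compact sets $B_i\subset Y$ and $B_i'\subset Y'$, such that
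 \begin{align*}
  b_ia_i=\mathrm{id}\text{ on }B_i',\qquad a_{i+1}b_i=\mathrm{id}\text{ on }B_i,\qquad a_i(B_i')\subset B_i,\qquad b_i(B_i)\subset B'_{i+1}.
 \end{align*}
 Given $a_i$ and $B_i'$, the embedding $ba_i$ is isotopic to the identity. By isotopy extension there is a contactomorphism $\psi$ of $Y'$, isotopic to the identity, with $\psi ba_i=\mathrm{id}$ on $B_i'$. Put $b_i=\psi b$, choose $B_i$ large, and construct $a_{i+1}$ in the same way. Then $a_{i+1}=a_i$ on $B_i'$ and $b_{i+1}=b_i$ on $B_i$. The two limits are mutually inverse contactomorphisms.
\end{proof}

A \textbf{full neighborhood} of a closed Legendrian $L$ is an open set contactomorphic to $J^1L$, with $L$ corresponding to the zero section.

\begin{Lemma}\label{lem:full}
 Every neighborhood of $L$ contains a full one. Let $U'\subset U$ be full neighborhoods of $L'$ and $L$, and assume that $L'$ is Legendrian isotopic to $L$ in $U$. Then the inclusion $U'\to U$ is isotopic to a contactomorphism.
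\end{Lemma}

\begin{proof}
 Let $\iota_0$ be a Weinstein chart, defined near the zero section of $J^1L$. Let $r^t$ be the contact flow which multiplies the fibers of $J^1L$ by $e^t$. Cutting off its Hamiltonian gives a compactly supported contact flow $\bar r^t$ on the given neighborhood, whose generator agrees with that of $r^t$ near $L$. The limit
 \begin{align}\label{eq:limit}
  \iota=\lim_{t\to\infty}\bar r^{t}\circ\iota_0\circ r^{-t}
 \end{align}
 is stationary on compact sets, and it is a contact embedding of all of $J^1L$.

 For the second statement we may assume that $L'=L$, by isotopy extension. The inclusion is then a contact embedding $a\colon J^1L\to J^1L$ which preserves the zero section. As $t\to\infty$ the embeddings $r^tar^{-t}$ converge, smoothly in $e^{-t}$, to the linearization of $a$ along the zero section. This is a vector bundle isomorphism, and hence a contactomorphism.
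\end{proof}

Let $\Sigma$ be a closed $(n-1)$-manifold, and let $s$ be the second coordinate on $\Sigma\times\R$. Let $g$ be a function on $\Sigma\times\R$ which equals $s$ outside a compact set and has $0$ as a regular value. It defines an embedded Legendrian
\begin{align*}
 C_g=\bigl\{\bigl(x,\;v\,dg(x),\;\tfrac23v^3\bigr)\ \big|\ v^2=g(x)\bigr\}\subset J^1(\Sigma\times\R),
\end{align*}
which is the double of $\{g\geq0\}$ and has its cusp edge at $g^{-1}(0)$. It equals $C_s$ outside a compact set. For large $S$ the set $W_g=\{g\geq0,\ s\leq S\}$ is a cobordism from $\Sigma$ to $g^{-1}(0)$. We note two properties.
\begin{itemize}
\item[C1)] For $n\geq6$ every $h$-cobordism on $\Sigma$ is of the form $W_g$. Indeed, it has an inverse \cite[Section~11]{Mil66}, so it embeds in $\Sigma\times\R$.
\item[C2)] If $W_g$ is a product, then $C_g$ is isotopic to $C_s$ by a compactly supported Legendrian isotopy. Indeed, an isotopy of $\Sigma\times\R$ moves $\{g\geq0\}$ to $\{s\geq0\}$, and we may then interpolate linearly between the two functions.
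\end{itemize}

Let $L$ be a closed Legendrian in a contact manifold $U$. A \textbf{cusp chart} is a contact embedding $\iota\colon J^1(\Sigma\times\R)\to U$ with $\iota^{-1}(L)=C_s$. Any germ of such a chart along the cusp edge extends to a cusp chart. To see this, use Equation~\eqref{eq:limit} with the contact flow which fixes the $\Sigma$-coordinates and multiplies $(s,p_\Sigma,p_s,z)$ by $(e^{2t},e^{3t},e^t,e^{3t})$. This flow preserves $C_s$, so its Hamiltonian vanishes there, and the cut-off flow preserves $L$.

\begin{proof}[Proof of Theorem~\ref{thm:jet}]
 Put $U_0=J^1N$, and let $L_0$ be the zero section. Let $\Sigma_0\subset N$ be the boundary of the union of the handles of index at most $2$ in a handle decomposition. It is connected, and $\pi_1(\Sigma_0)\cong\pi_1(N)$. Since $C_s\cong\Sigma_0\times\R$, the Legendrian neighborhood theorem gives a cusp chart $\iota_0$ for $L_0$ along $\Sigma_0$. By C1 we may choose $g_0$ such that $W_{g_0}$ is an $h$-cobordism with the same torsion as the given one from $N$ to $N'$.

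 We define $L_i$ and $U_i$ for $i=1,2,3$ inductively.
 \begin{itemize}
 \item Let $L_{i+1}\subset U_i$ be obtained from $L_i$ by replacing $\iota_i(C_s)$ with $\iota_i(C_{g_i})$.
 \item Let $U_{i+1}\subset U_i$ be a full neighborhood of $L_{i+1}$.
 \item Put $\Sigma_{i+1}=g_i^{-1}(0)$. A collar of it in which $g_i$ is the second coordinate gives a germ of a cusp chart for $L_{i+1}$. Extend this to a cusp chart $\iota_{i+1}$ in $U_{i+1}$.
 \item Choose $g_{i+1}$ on $\Sigma_{i+1}\times\R$ such that $W_{g_{i+1}}$ is inverse to $W_{g_i}$.
 \end{itemize}

 We claim that $L_{i+2}$ is Legendrian isotopic to $L_i$ in $U_i$. The scaling flow above shrinks the part where $C_{g_{i+1}}$ differs from $C_s$ into the region where $\iota_{i+1}$ is given by the collar. After this isotopy, $L_{i+2}$ is obtained from $L_i$ by inserting $\iota_i(C_g)$, where $g$ is the rescaled $g_{i+1}$ on the collar and is $g_i$ elsewhere. Now $W_g\cong W_{g_i}\cup W_{g_{i+1}}$ is a product, so the claim follows from C2.

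 By Lemma~\ref{lem:full} both $U_2\to U_0$ and $U_3\to U_1$ are isotopic to contactomorphisms. So up to isotopy $U_2\to U_1$ has both a left and a right inverse. It is therefore invertible up to isotopy, and so is $U_1\to U_0$. Lemma~\ref{lem:mazur} now gives $J^1L_1\cong U_1\cong J^1N$.

 It remains to identify $L_1$. It is obtained from $N$ by replacing a collar $\Sigma_0\times[0,1]$ with the double of $W_{g_0}$ along $\Sigma_1$. Attach $W_{g_0}\times[0,1]$ to one end of $N\times[0,1]$ along this collar. The result is an $h$-cobordism from $N$ to $L_1$ with the same torsion as $W_{g_0}$. An $h$-cobordism on $N$ is determined by its torsion \cite[Section~11]{Mil66}, so $L_1$ is diffeomorphic to $N'$.
\end{proof}

\end{document}
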